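\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\age}{\operatorname{age}}
\newcommand{\emb}{\operatorname{Emb}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\seq}{\operatorname{seq}}
\newcommand{\Mon}{\mathfrak C}

\begin{document}

\title[Ramsey expansions of monadically NIP structures]{Ramsey expansions of monadically NIP homogeneous structures via the partite construction}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Lee recently derived the Ramsey properties of convexly ordered trees and $C$-relations from the partite construction, and asked whether trees with fixed branch labels can be treated in the same way.
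We answer this question positively, and extend the method to every monadically NIP structure that is homogeneous in a finite relational language.
Each such structure has a finitely bounded homogeneous Ramsey expansion in a finite relational language.
The main step is to show that its age is quantifier-free definable in a finite iterate of a decorated tree construction.
This also shows that the age is well-quasi-ordered and has at most exponential growth, as conjectured by Braunfeld and Laskowski.
Milliken's tree theorem is not used.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

For finite structures $\mb A,\mb B,\mb C$ and $r\ge2$, write $\mb C\to(\mb B)^{\mb A}_r$ if each $r$-coloring of the set $\emb(\mb A,\mb C)$ of embeddings is constant on $\beta\circ\emb(\mb A,\mb B)$ for some $\beta\in\emb(\mb B,\mb C)$.
A class is \emph{Ramsey} if it contains such a \emph{witness} $\mb C$ for all its members $\mb A,\mb B$ and all $r$.
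A homogeneous structure is Ramsey if its age is.
We call a countably infinite structure \emph{finitely homogeneous} if it is homogeneous in a finite relational language.
A central open question, going back to Bodirsky, Pinsker and Tsankov \cite{BPT13}, asks whether every finitely homogeneous structure has a finitely homogeneous Ramsey expansion.
The analogous statement for $\omega$-categorical structures is false \cite{EHN19}.

Most positive answers come from the partite construction, often through the locally finite subclass theorem of Hubi\v cka and Ne\v set\v ril \cite{HN19}.
Trees long stayed outside this method, and were handled by Milliken's theorem \cite{Mil79} or by direct arguments; see \cite{Bod15,HK26,Sok15}.
Lee \cite{Lee26} showed that the partite construction, followed by transfers of witnesses, gives the Ramsey property for three such classes.
They are the class $\mc{CT}$ of convexly ordered meet trees and the classes $\mc C^<$ and $\mc C^<_{\mathrm{Bin}}$ of convexly ordered $C$-relations with arbitrary and with binary branching.
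Lee asked whether the same can be done for the classes $\mc{DT}_m$ of trees with $m$ fixed branch labels \cite[Question 7.6]{Lee26}.

We replace this list of classes by a general hypothesis.
A structure is \emph{monadically NIP} if no expansion of a model of its theory by unary predicates has the independence property.

\subsection*{Main results and method}

\begin{theorem}\label{thm:main}
Every finitely homogeneous monadically NIP structure has an expansion that is finitely homogeneous, finitely bounded and Ramsey.
\end{theorem}

The hypothesis has a purely combinatorial form.
In Section \ref{sec:graft} we define an operation $\mc E\mapsto G(\mc E)$ that builds trees whose nodes carry structures from $\mc E$.
A class is \emph{arboreal} if it arises from a class of structures of bounded size by finitely many uses of this operation, finite labelings, quantifier-free definitions and passage to subclasses.

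\begin{theorem}\label{thm:structure}
For a finitely homogeneous structure $\mb M$ the following are equivalent.
\begin{enumerate}
\item $\mb M$ is monadically NIP.
\item For some $c$ and all $n\ge1$, $\age(\mb M)$ has at most $c^n$ members of size $n$ up to isomorphism.
\item $\age(\mb M)$ is arboreal.
\end{enumerate}
In this case $\age(\mb M)$ is well-quasi-ordered under embeddings, even with labels from a well-quasi-order.
Moreover, every hereditary subclass of $\age(\mb M)$ is a finite union of quantifier-free reducts of finitely bounded Ramsey classes with the joint embedding property.
\end{theorem}

Thus the question of Bodirsky, Pinsker and Tsankov has a positive answer for every Fra\"iss\'e class of at most exponential growth in a finite relational language.
Lee's three classes and the classes $\mc{DT}_m$, presented relationally, all have such growth.
Theorem \ref{thm:main} does not assume that any tree is visible in the structure.

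Our Ramsey-theoretic inputs are Lee's witnesses, Ramsey's theorem and the product Ramsey theorem.
The first transfer answers Lee's question.

\begin{theorem}\label{thm:DT}
For every $m\ge2$, Ramsey witnesses for $\mc{DT}_m$ can be obtained by finitely many explicit transfers from the witnesses that the partite construction gives in \cite{Lee26}.
\end{theorem}

The Ramsey property of $\mc{DT}_m$ is due to Soki\'c \cite{Sok15}; only the derivation is new here.
From it we obtain witnesses for decorated trees.
That step is a variant, with several kinds of decoration, of a theorem of Basso and Tsankov \cite{BT23}.
We then pass to arbitrary hereditary subclasses, which makes it possible to treat all arboreal classes.

The other half of the paper proves that monadic NIP implies arboreality.
We first use indiscernible sequences to find tree decompositions of bounded width.
This is not enough, because disjoint unions of paths have bounded width and are not well-quasi-ordered.
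We therefore show that homogeneity lets us cut every long repetitive stretch of a decomposition.
Repeating such cuts produces nested decorated trees of bounded nesting depth.

\subsection*{Model-theoretic context}

Monadic NIP was introduced by Baldwin and Shelah \cite{BS85}.
Extending a question of Macpherson \cite[Question 2.2.7]{Mac11}, Braunfeld and Laskowski \cite[Conjecture 1]{BL21} conjectured that for homogeneous $\omega$-categorical structures it is equivalent to at most exponential growth, and to having a well-quasi-ordered age.
They proved (2)$\Rightarrow$(1) of Theorem \ref{thm:structure}.
We prove both implications out of monadic NIP when the language is finite.
The monadically stable case is covered by the classifications of Lachlan \cite{Lac92} and Bodor \cite{Bdr20}.

Several of our tools come from combinatorics.
The recursion in Section \ref{sec:width} is modeled on the construction of tree decompositions from balanced separators \cite{RS95}.
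Duron, M\"ahlmann and Toru\'nczyk \cite{DMT26} obtain bounded clique-width from monadic NIP for graph classes that are assumed to be well-quasi-ordered with two labels.
Section \ref{sec:nest} is in the spirit of factorization forests \cite{Sim90,Col07}.
Its closest predecessor is the work of Dumas and Lopez \cite{DL26}, who represent labeled well-quasi-ordered graph classes of bounded clique-width by trees with gap embeddings.
In our setting both bounded width and well-quasi-ordering are conclusions.

\subsection*{Organization of the paper}

Section \ref{sec:pre} fixes terminology and states the results we quote.
Section \ref{sec:DT} proves Theorem \ref{thm:DT}, and Section \ref{sec:graft} develops the Ramsey theory of arboreal classes.
Sections \ref{sec:width} and \ref{sec:nest} prove the structure theorem and deduce Theorems \ref{thm:main} and \ref{thm:structure}.
Section \ref{sec:discussion} describes what remains open.

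\section{Preliminaries}\label{sec:pre}

We write $[m]=\{1,\dots,m\}$.
Trees grow upward from the root, and $\lhd$ is the tree order.

\subsection{Classes and Ramsey covers}

Except for the tree classes of Section \ref{sec:DT}, languages are finite and relational.
A \emph{class} consists of finite structures, contains the empty structure, and is closed under isomorphisms and substructures.
It is \emph{finitely bounded} if it is defined by finitely many forbidden substructures.
We write $\mc K^\Lambda$ for the members of $\mc K$ with elements labeled by $\Lambda$.
If $\Lambda$ is finite, the labels are regarded as unary predicates.

A \emph{reduct map} $\Phi$ assigns to each member of a class a structure on the same universe, defined by fixed quantifier-free formulas.
As the languages are finite, a universe-preserving assignment is a reduct map whenever each embedding $\mb A\to\mb B$ is also an embedding $\Phi(\mb A)\to\Phi(\mb B)$.

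\begin{definition}
A \emph{Ramsey age} is a finitely bounded Ramsey class with the joint embedding property (JEP) whose members are linearly ordered by a symbol $<$.
A class is \emph{Ramsey covered} if it equals $\Phi_1(\mc R_1)\cup\dots\cup\Phi_p(\mc R_p)$ for some Ramsey ages $\mc R_i$ and reduct maps $\Phi_i$.
\end{definition}

\begin{fact}[Mottet--Pinsker \cite{MP21}]\label{fact:MP}
Let $\mb N$ be a finitely bounded homogeneous Ramsey structure.
The model-complete core of any first-order reduct of $\mb N$ is a first-order reduct of a finitely bounded homogeneous Ramsey substructure of $\mb N$.
\end{fact}

\begin{lemma}\label{lem:expansion}
If $\mb M$ is finitely homogeneous and $\age(\mb M)$ is Ramsey covered, then $\mb M$ has a finitely homogeneous, finitely bounded Ramsey expansion.
\end{lemma}

\begin{proof}
By JEP, $\age(\mb M)=\Phi(\mc R)$ for a single Ramsey age $\mc R$.
The class $\mc R$ has amalgamation \cite{Nes05}; let $\mb N$ be its Fra\"iss\'e limit.
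The structures $\mb M$ and $\Phi(\mb N)$ are $\omega$-categorical and have the same age, so each embeds into the other.
Add to both the complements of all relations and of equality.
Then $\mb M$, being homogeneous, is the model-complete core of $\Phi(\mb N)$.
Apply Fact \ref{fact:MP}, and add the relations of $\mb M$, which are quantifier-free definable, to the resulting structure.
\end{proof}

Let $\mc D$ be a Ramsey age whose members are partitioned by unary predicates into colors $1,\dots,p$.
Let $\mc R_1,\dots,\mc R_p$ be Ramsey ages with nonempty members.
The class $\mc D[\mc R_1,\dots,\mc R_p]$ of \emph{lexicographic sums} is formed by replacing each element of color $j$ in a member of $\mc D$ by a nonempty \emph{block} from $\mc R_j$.
Its language records the partition into blocks, the quotient, the structure of each block, and the lexicographic order.
The next lemma is well known.

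\begin{lemma}\label{lem:lex}
$\mc D[\mc R_1,\dots,\mc R_p]$ is a Ramsey age.
\end{lemma}

\begin{proof}
Finite boundedness and JEP are inherited from the factors.
The Ramsey property is a simple case of the induced partite construction.
Let $\mb A,\mb B$ have quotients $\bar{\mb A},\bar{\mb B}$, and take $\mb C_0\to(\bar{\mb B})^{\bar{\mb A}}_r$ in $\mc D$.
Form the first picture by replacing each element of color $j$ in $\mb C_0$ by a block that embeds all blocks of $\mb B$ of that color.
For each $\gamma\in\emb(\bar{\mb A},\mb C_0)$ in turn, enlarge the blocks over the image of $\gamma$ by the product Ramsey theorem (see \cite{Bod15}).
We do so in such a way that every coloring is constant on the embeddings of $\mb A$ over $\gamma$ in some copy of the previous picture lying over the identity of $\mb C_0$.
Going backward from the last picture, we find a copy of the first in which the color of an embedding depends only on its quotient map.
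The choice of $\mb C_0$ finishes the proof.
\end{proof}

\subsection{Monadic NIP}

Indiscernible sequences consist of finite tuples from a monster model.
A sequence is \emph{endless} if it is infinite and has no first or last term.
We use the corrected version of \cite{BL21}.

\begin{fact}[{\cite[Theorem 1.1]{BL21}}]\label{fact:BL}
A complete monadically NIP theory has the following properties.
\begin{enumerate}
\item (dp-minimality) If $I,J$ are infinite mutually indiscernible sequences and $c$ is an element, then $I$ or $J$ is indiscernible over $c$.
\item (Endless indiscernible triviality) An endless indiscernible sequence that is indiscernible over each element of a set $X$ is indiscernible over $X$.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite[Theorem 1.2]{BL21}}]\label{fact:growth}
If a finitely homogeneous structure is not monadically NIP, then for some $l$ and all large $n$ its age has at least $\lfloor n/l\rfloor!$ members of size $n$ up to isomorphism.
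\end{fact}

\section{Trees with fixed branch labels}\label{sec:DT}

Let $\sqsubseteq$ be the prefix order on words and $\sqcap$ the longest common prefix.
Up to isomorphism, the members of $\mc{DT}_m$ are the finite $\sqcap$-closed sets of words over $[m]$.
They carry $\sqcap$, the prefix order, and the relations $R_i(u,v)\Leftrightarrow ui\sqsubseteq v$.
A map between such sets that preserves every $R_i$ is an embedding.

The \emph{shape} of a tuple of finite sequences of integers records the lengths of its entries, the lengths of their pairwise meets, and their lexicographic order.
We write $d^{\le N}$ for the sequences of length at most $N$ over $\{0,\dots,d-1\}$.

\begin{fact}[Lee \cite{Lee26}]\label{fact:Lee}
The partite construction yields the following.
\begin{enumerate}
\item $\mc C^<_{\mathrm{Bin}}$ is a Ramsey class.
\item For all $d,N,n,r$ there is $D$ with the following property.
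For every $r$-coloring of the $n$-tuples from $D^{\le N}$ there is a shape-preserving map $g:d^{\le N}\to D^{\le N}$ such that the color of $g(\bar c)$ depends only on the shape of $\bar c$.
\end{enumerate}
\end{fact}

Item (1) is \cite[Theorem 6.11]{Lee26}.
Item (2) follows by applying the Ramsey property of trees with level predicates \cite[Corollary 5.5(2)]{Lee26} once for each shape.

\begin{proof}[Proof of Theorem \ref{thm:DT}]
First let $m=2$.
For nonempty $\mb A\in\mc{DT}_2$, add a new leaf in each unused direction at each vertex, and let $L(\mb A)\in\mc C^<_{\mathrm{Bin}}$ be the structure on the new leaves.
Every member of $\mc C^<_{\mathrm{Bin}}$ with at least two elements has this form.
Each vertex of $\mb A$ is a meet of two new leaves.
So an embedding $L(\mb A)\to L(\mb B)$ induces an embedding $\mb A\to\mb B$, compatibly with composition.
Every $\alpha\in\emb(\mb A,\mb B)$ arises in this way: send the leaf added in direction $i$ at $u$ to any new leaf in direction $i$ from $\alpha(u)$.
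Hence $L(\mb C)\to(L(\mb B))^{L(\mb A)}_r$ implies $\mb C\to(\mb B)^{\mb A}_r$.

Now let $m\ge3$, and assume the result for $m-1$.
Each word over $[m]$ is uniquely of the form
\[
\langle p,c\rangle=m^{c_0}p_1m^{c_1}\cdots p_\ell m^{c_\ell},
\qquad p\in[m-1]^\ell,\quad c=(c_0,\dots,c_\ell)\in\omega^{\ell+1}.
\]
Let $u=\langle p,c\rangle$ and $v=\langle p',c'\rangle$, with $|p|=\ell$.
For $i<m$ we have
\begin{equation}\label{eq:dir}
\begin{aligned}
R_i(u,v)&\iff pi\sqsubseteq p'\text{ and }c\sqsubseteq c',\\
R_m(u,v)&\iff p\sqsubseteq p',\ |c\sqcap c'|=\ell\text{ and }c_\ell<c'_\ell.
\end{aligned}
\end{equation}
We will control $c$ by Fact \ref{fact:Lee}(2) and $p$ by induction.

For $\mb A\in\mc{DT}_m$, define $\mb A^*\in\mc{DT}_{m-1}$ as follows.
Give each vertex $u$ a new child $u'$ in direction $1$.
Move the subtrees in directions $1$ and $m$ at $u$ to directions $1$ and $2$ at $u'$.
Each $\alpha\in\emb(\mb A,\mb B)$ extends to $\alpha^*\in\emb(\mb A^*,\mb B^*)$.

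Let $\pi$ embed $\mb A^*$ into $\mb P=[m-1]^{\le N}$.
For $u\in A$ with $\pi(u)=p_1\cdots p_\ell$, put $p_0=0$ and define $c^\pi(u)\in(2m)^{\ell+1}$ by
\[
c^\pi(u)_j=
\begin{cases}
2p_j+1&\text{if }j=|\pi(w)|\text{ for some }w\in A\text{ with }R_m(w,u),\\
2p_j&\text{otherwise.}
\end{cases}
\]
Let $u\ne v$ in $A$, $w=u\sqcap v$ and $\ell=|\pi(w)|$.
Up to exchanging $u$ and $v$, one of three cases occurs.
\begin{itemize}
\item $R_i(u,v)$ for some $i<m$. Then $c^\pi(u)\sqsubseteq c^\pi(v)$.
\item $R_m(w,v)$. Then $c^\pi(u)$ and $c^\pi(v)$ first differ at position $\ell$, where $c^\pi(u)$ is smaller.
\item $R_i(w,u)$ and $R_j(w,v)$ with $i<j<m$. Then they first differ at position $\ell+1$, where $c^\pi(u)$ is smaller.
\end{itemize}
By \eqref{eq:dir}, the map $e_\pi(u)=\langle\pi(u),g(c^\pi(u))\rangle$ is an embedding for every shape-preserving $g$.
The three cases also show that, for $\sigma\in\emb(\mb B^*,\mb P)$ and $\alpha\in\emb(\mb A,\mb B)$,
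\begin{equation}\label{eq:shape}
(c^\sigma(\alpha(u)))_{u\in A}\quad\text{and}\quad(c^{\sigma\alpha^*}(u))_{u\in A}\quad\text{have the same shape.}
\end{equation}

Choose $N$ with $\mb P\to(\mb B^*)^{\mb A^*}_r$.
Take $D$ from Fact \ref{fact:Lee}(2) for $|A|$-tuples from $(2m)^{\le N+1}$ and $r^{|\emb(\mb A^*,\mb P)|}$ colors.
Let $\mb C$ be the prefix-closed set of all $\langle p,c\rangle$ with $p\in P$ and $c\in D^{|p|+1}$.
Let $\chi$ be an $r$-coloring of $\emb(\mb A,\mb C)$.
Color a tuple $(c_u)_{u\in A}$ by the function
\[
\pi\longmapsto\chi\bigl(u\mapsto\langle\pi(u),c_u\rangle\bigr),\qquad \pi\in\emb(\mb A^*,\mb P),
\]
using a fixed color where the right side is undefined.
Let $g$ be given by Fact \ref{fact:Lee}(2).
Choose $\sigma\in\emb(\mb B^*,\mb P)$ such that $\pi\mapsto\chi(e_\pi)$ is constant on $\sigma\circ\emb(\mb A^*,\mb B^*)$.
By \eqref{eq:shape}, $\chi(e_\sigma\circ\alpha)=\chi(e_{\sigma\alpha^*})$ for all $\alpha\in\emb(\mb A,\mb B)$.
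Thus $\mb C\to(\mb B)^{\mb A}_r$.
\end{proof}

\section{Graftings and arboreal classes}\label{sec:graft}

\subsection{Graftings}

Let $\mc E$ be a class with a distinguished unary predicate.
Elements satisfying it are \emph{holes}, and the others are \emph{atoms}.

\begin{definition}
An \emph{$\mc E$-grafting} $\Gamma$ is a finite rooted tree in which each node $v$ carries a nonempty \emph{decoration} $\mb E_v\in\mc E$, and the children of $v$ are attached to distinct holes of $\mb E_v$.
Holes may be left vacant.
An \emph{embedding} $\Gamma\to\Gamma'$ is a map $f$ on nodes together with embeddings $f_v:\mb E_v\to\mb E'_{f(v)}$, such that the subtree attached to a hole $h\in E_v$ is mapped into the subtree attached to $f_v(h)$.

An atom $z$ \emph{lies over} $y\in E_v$ if $z=y$ or $z$ occurs in the subtree attached to $y$.
For atoms $x,x'$, possibly equal, let $x\wedge x'$ be the meet of the nodes containing them.
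The structure $[\Gamma]$ has the atoms as its universe.
For each relation symbol $R$ of $\mc E$, including equality, it has the relation
\[
R^*(x,x';z_1,\dots,z_a)\iff\text{the $z_i$ lie over elements $y_i$ with }\mb E_{x\wedge x'}\models R(y_1,\dots,y_a).
\]
Let $G(\mc E)$ consist of all the structures $[\Gamma]$ and the empty structure.
\end{definition}

Embeddings of graftings induce embeddings of these structures.
Call a grafting \emph{reduced} if it has no vacant hole and every decoration has an atom or at least two holes.
A nonempty set $X$ of atoms \emph{spans} a reduced grafting.
Its nodes are the $x\wedge x'$ with $x,x'\in X$, and in their decorations we keep the elements over which some member of $X$ lies.
In particular, $G(\mc E)$ is closed under substructures.

A reduced grafting can be recovered from $[\Gamma]$.
Its nodes correspond to the sets
\[
V(x,x')=\{z:{=^*}(x,x';z,z)\},
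\]
and its decorations are the quotients of these sets by ${=^*}(x,x';\cdot,\cdot)$.
Hence, for reduced $\Gamma,\Delta$, every embedding $[\Gamma]\to[\Delta]$ comes from an embedding $\Gamma\to\Delta$.

This description also shows that $G(\mc E)$ is finitely bounded if $\mc E$ is.
Indeed, suppose that all substructures of a structure up to a suitable fixed size lie in $G(\mc E)$.
Then the sets $V(x,x')$ contain $x,x'$ and are pairwise nested or disjoint, and each carries a well-defined quotient in $\mc E$.
The atoms of this quotient are singletons, and its holes are the maximal smaller sets of the family.
These data form a reduced grafting.

\begin{proposition}\label{prop:graft}
Let $\mc E=\mc E_1\cup\dots\cup\mc E_p$, where the $\mc E_i$ are Ramsey ages with nonempty members in a common language, and a unary predicate marks exactly the elements of members of $\mc E_i$.
Then $G(\mc E)$, with the lexicographic order added, is a finite union of Ramsey ages.
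\end{proposition}

\begin{proof}
The lexicographic order of the atoms is quantifier-free definable, and $G(\mc E)$ is finitely bounded.
Let $\mc O$ be the class of linear orders colored with $p$ colors.
It is a Ramsey age by Ramsey's theorem.
By Lemma \ref{lem:lex}, so is the class $\mc O[\mc E_1,\dots,\mc E_p]$ of finite sequences of decorations.
Let $\seq\Gamma$ list the decorations of $\Gamma$ in preorder, with subtrees ordered as their holes are.
An embedding $\Gamma\to\Delta$ induces an embedding $\seq\Gamma\to\seq\Delta$.

\emph{Case 1: some member of $\mc E$ has two holes.}
Attaching two graftings to these holes gives JEP.
Let $\Gamma,\Delta$ be reduced, and choose a sequence $\bar{\mb E}=(\mb E_1,\dots,\mb E_N)$ with $\bar{\mb E}\to(\seq\Delta)^{\seq\Gamma}_r$.
Build a grafting $W$ with at least two vacant holes in which $\mb E_1,\dots,\mb E_N$ decorate distinct leaves.
Let $h_1,\dots,h_m$ be its vacant holes.
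For a prefix-closed $\mb D\in\mc{DT}_m$, form $W(\mb D)$ by taking a copy $W_u$ of $W$ for each $u\in D$ and attaching $W_{ui}$ to the hole $h_i$ of $W_u$.

An embedding $\gamma:\seq\Gamma\to\bar{\mb E}$ maps each decoration of $\Gamma$ into a leaf of $W$, and so maps each hole to some $h_i$.
Using $i$ as the branch label turns the nodes of $\Gamma$ into a tree $\Gamma^\gamma\in\mc{DT}_m$.
Each $\phi\in\emb(\Gamma^\gamma,\mb D)$ gives an embedding $\phi*\gamma:\Gamma\to W(\mb D)$, which maps the decoration at $v$ into $W_{\phi(v)}$ according to $\gamma$.
For embeddings $\alpha:\Gamma\to\Delta$, $\beta:\seq\Delta\to\bar{\mb E}$ and $\psi:\Delta^\beta\to\mb D$, the node map of $\alpha$ embeds $\Gamma^{\beta\alpha}$ into $\Delta^\beta$, and
\begin{equation}\label{eq:star}
(\psi*\beta)\circ\alpha=(\psi\alpha)*(\beta\alpha).
\end{equation}

Let $\mb D_0\in\mc{DT}_m$ embed all the $\Delta^\beta$.
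Apply Theorem \ref{thm:DT} once for each $\gamma$ to obtain a prefix-closed $\mb D$ with the following property.
For every $r$-coloring $\chi$ of $\emb([\Gamma],[W(\mb D)])$ there is $\delta:\mb D_0\to\mb D$ such that $\chi((\delta\phi)*\gamma)$, for $\phi\in\emb(\Gamma^\gamma,\mb D_0)$, depends only on $\gamma$.
This defines a coloring of the $\gamma$'s, arbitrary where no $\phi$ exists.
Choose $\beta$ monochromatic for it, and any $\psi:\Delta^\beta\to\mb D_0$.
By \eqref{eq:star}, $(\delta\psi)*\beta$ is monochromatic for $\chi$.

\emph{Case 2: no member of $\mc E$ has two holes.}
Every grafting is now a path.
Call $i$ \emph{terminal} if no member of $\mc E_i$ has a hole.
Fix a terminal index $i$, if there is one.
Let $\mc O'\subseteq\mc O$ consist of the orders with no terminal color, except possibly $i$ on the last element.
This is a Ramsey age: remove that element, take a witness, and append the element again.

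Every member of $\mc O'[\mc E_1,\dots,\mc E_p]$ extends to a grafting.
To see this, use JEP to give each nonterminal term a hole, and attach each term to the preceding one.
In this case embeddings of graftings are the same as embeddings of their sequences.
By Lemma \ref{lem:lex}, the graftings using no terminal index other than $i$ give a Ramsey age.
These finitely many classes cover $G(\mc E)$.
\end{proof}

\subsection{Hereditary subclasses}

\begin{definition}
The \emph{arboreal} classes form the least family that contains every class of structures of bounded size and is closed under the following operations:
$\mc K\mapsto\mc K^\Lambda$ for finite $\Lambda$; passing to a subclass of $\Phi(\mc K)$ for a reduct map $\Phi$; and $\mc E\mapsto G(\mc E)$.
\end{definition}

\begin{theorem}\label{thm:arboreal}
Every arboreal class $\mc K$ has the following properties.
\begin{enumerate}
\item It has at most exponential growth.
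\item For every well-quasi-order $\Lambda$, $\mc K^\Lambda$ is well-quasi-ordered under embeddings that do not decrease labels.
\item For every finite $\Lambda$, every subclass of $\mc K^\Lambda$ is Ramsey covered.
\end{enumerate}
\end{theorem}

\begin{proof}
Classes of bounded size satisfy (1) and (2).
For (3), note that the age of a finite ordered structure with all elements named by predicates is a Ramsey age.
The three properties pass to finite labelings and to subclasses of reducts; for (3), take preimages.
It remains to assume them for $\mc E$ and prove them for $G(\mc E)$.

(1) The decorations of a reduced grafting with $n$ atoms have at most $3n$ elements in total.
So there are only exponentially many choices for the tree and its decorations.

(2) We use the argument of Nash-Williams \cite{NW63}.
Suppose there is a bad sequence of reduced graftings with labeled atoms.
Choose one whose terms successively have as few nodes as possible.
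By minimality, the subgraftings attached to the root holes of its terms form a well-quasi-order.
Label each root hole by its subgrafting.
By (2) for $\mc E$, some labeled root decoration embeds into a later one.
This extends to an embedding of the graftings, a contradiction.

(3) The class $G(\mc E)^\Lambda$ is the image of $G(\mc E^\Lambda)$ under a reduct map.
So it suffices to treat a subclass $\mc I$ of $G(\mc E)$.
By (2), $\mc I$ is defined inside $G(\mc E)$ by finitely many forbidden substructures, say of size at most $n$.
For $\mb T\in G(\mc E)$, let $s(\mb T)$ be the set of isomorphism types of its nonempty substructures of size at most $n$.
For a set $s$ of such types put
\[
\mc I_s=\{\mb T\in G(\mc E):s(\mb T)\subseteq s\}.
\]
Our class $\mc I$ has this form.
We prove that $\mc I_s$ is Ramsey covered by induction on $|s|$.
The case $s=\emptyset$ is trivial.

Let $\mb E\in\mc E$, and let $\mb T_h\in G(\mc E)$ for each hole $h$ of $\mb E$.
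Write $\mb E[\mb T_h]$ for the result of attaching each $\mb T_h$ to $h$, with $h$ vacant if $\mb T_h$ is empty.
A substructure of size at most $n$ meets each $\mb T_h$ in at most $n$ elements.
Therefore
\begin{equation}\label{eq:mono}
s(\mb T'_h)\subseteq s(\mb T_h)\text{ for all }h\quad\Longrightarrow\quad s(\mb E[\mb T'_h])\subseteq s(\mb E[\mb T_h]).
\end{equation}

For each $s'\subsetneq s$, induction gives finitely many classes $\mc K_j=\Phi_j(\mc R_j)\subseteq\mc I_{s'}$, $j\in J(s')$, that contain all nonempty members of $\mc I_{s'}$.
Here each $\mc R_j$ is a Ramsey age with a nonempty member, and we take the sets $J(s')$ disjoint.
Put $\mc K_*=\mc I_s$.
Consider structures $\mb E\in\mc E$ in which each hole $h$ has a label $\lambda(h)\in\{*\}\cup\bigcup_{s'}J(s')$.
Call such an $\mb E$ \emph{admissible} if $\mb E[\mb T_h]\in\mc I_s$ whenever $\mb T_h\in\mc K_{\lambda(h)}$ for all $h$.

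Since the $\mb T_h$ may be empty, admissibility is hereditary.
By (3) for $\mc E$, the admissible structures form a finite union $\bigcup_i\Psi_i(\mc D_i)$ with each $\mc D_i$ a Ramsey age.
Add the definable labels to the language of $\mc D_i$.
Let $\mc E_i$ be the class of lexicographic sums over $\mc D_i$ in which holes labeled $j$ are replaced by blocks from $\mc R_j$, and all other elements remain singletons.
In $\mc E_i$, only the elements labeled $*$ count as holes.
Mark the classes $\mc E_i$ by distinct predicates, and let $\mc E'$ be their union.
By Lemma \ref{lem:lex} and Proposition \ref{prop:graft}, $G(\mc E')$ is Ramsey covered.

An $\mc E'$-grafting determines a member of $G(\mc E)$ on the same atoms.
Replace each decoration by the image under $\Psi_i$ of its quotient, and attach to each hole labeled $j$ the image under $\Phi_j$ of its block.
This commutes with embeddings, so it defines a reduct map $\Theta$ on $G(\mc E')$.
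By admissibility and induction on the number of nodes, the image of $\Theta$ lies in $\mc I_s$.

Conversely, let $s(\mb T)=s$ and consider the reduced grafting of $\mb T$.
The nodes whose subgraftings also have $s$-value $s$ form a subtree containing the root.
At these nodes, label a hole $h$ by $*$ if $s(\mb T_h)=s$.
Otherwise label it by some $j\in J(s(\mb T_h))$ with $\mb T_h\in\mc K_j$.
The labeled decorations are admissible by \eqref{eq:mono}, so $\mb T$ is in the image of $\Theta$.
Hence
\[
\mc I_s=\Theta(G(\mc E'))\cup\bigcup_{s'\subsetneq s}\mc I_{s'},
\]
which is Ramsey covered.
\end{proof}

\section{Tree decompositions of bounded width}\label{sec:width}

In this section and the next, $\mb M$ is finitely homogeneous and monadically NIP.
Fix $k\ge2$ bounding the arities of its relations.
We work in a monster model $\Mon$, and identify members of $\age(\mb M)$ with finite subsets of $\Mon$.
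By quantifier elimination, the type of a tuple is determined by the types of its subtuples of length at most $k$.
We write $\bar a\equiv_S\bar b$ for equality of types over $S$, and $X^c$ for $\Mon\setminus X$.

\begin{definition}
A finite set $S\subseteq\Mon$ \emph{guards} a set $X\subseteq\Mon$ if, for all finite tuples $\bar a,\bar b$ from $X$,
\[
\bar a\equiv_S\bar b\quad\Longrightarrow\quad\bar a\equiv_{S\cup X^c}\bar b.
\]
The set $S$ may meet $X$, and $X$ need not be definable.
\end{definition}

\begin{lemma}\label{lem:cut}
Let $J$ be an endless indiscernible sequence of elements, and let $Z$ be the set of elements over which $J$ is not indiscernible.
Then some finite set guards both $Z$ and $Z^c$.
\end{lemma}

\begin{proof}
Let $\varphi(\bar x,\bar y)$ be an atomic formula in at most $k$ variables.
Regard it as a $0$--$1$ matrix whose rows are tuples from $Z$ and whose columns are tuples from $Z^c$.
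We claim that it has finitely many distinct rows, and hence finitely many distinct columns.
The lemma then follows from quantifier elimination, taking a finite set whose tuples separate the distinct rows and the distinct columns of all these matrices.

Suppose there are infinitely many distinct rows.
Inductively choose $\bar c_i,\bar c_i'$ from $Z$ and $\bar d_i$ from $Z^c$, for $i<\omega$, such that the rows $\bar c_i,\bar c'_i$ agree at $\bar d_j$ for $j<i$ and disagree at $\bar d_i$.
Put $\bar e_i=\bar c_i\bar c_i'$.
For each entry $c$ of $\bar e_i$, at most $2k$ terms of $J$ witness that $J$ is not indiscernible over $c$.
So some subsequence $W_i$ of $J$ of length $4k^2$ fails to be indiscernible over each entry of $\bar e_i$.

By Fact \ref{fact:BL}(2), $J$ is indiscernible over $D=\bigcup_j\bar d_j$.
Move each $\bar e_i$ by an automorphism that fixes $D$ and sends $W_i$ to $W_0$.
The pattern of agreements and disagreements is unchanged, and now $W_0$ is not indiscernible over any entry of any $\bar e_i$.
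The latter is a first-order condition over $W_0$.

By Ramsey's theorem and compactness, we may replace $(\bar e_i\bar d_i)_{i<\omega}$ by a sequence indexed by $\mathbb Q$ that is indiscernible over $J$.
The new sequence keeps the pattern and the condition over $W_0$, and $J$ is still indiscernible over all the $\bar d_i$ together.
So $J$ and $I=(\bar d_i)_{i\in\mathbb Q}$ are mutually indiscernible.
The pattern shows that $I$ is not indiscernible over $\bar e_0$.
By Fact \ref{fact:BL}(2), it is not indiscernible over some entry $c$ of $\bar e_0$.
Neither is $J$, which contradicts dp-minimality.
\end{proof}

\begin{lemma}\label{lem:balanced}
There are $s,N\ge1$ such that every set $S$ of $N$ elements has the following property.
For some $Z\subseteq\Mon$, both $S\cap Z$ and $S\setminus Z$ have more than $s$ elements, and a set of size at most $s$ guards both $Z$ and $Z^c$.
\end{lemma}

\begin{proof}
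Let $(a_i)_{i\in\mathbb Q}$ be a nonconstant indiscernible sequence of elements, and apply Lemma \ref{lem:cut} to $(a_i)_{0<i<1}$.
The resulting set $Z$ contains $a_i$ exactly when $0<i<1$.
Up to automorphisms there are finitely many such sequences, since each is determined by the type of an increasing $k$-tuple.
So the guards have size at most a fixed $s\ge1$.

There are finitely many $k$-types.
By compactness, every sufficiently long finite indiscernible sequence of distinct elements therefore has the type of a subsequence of an infinite one.
By Ramsey's theorem, for large $N$ the set $S$ contains such a sequence of length at least $2s+2$.
Extend it to a sequence indexed by $\mathbb Q$, placing exactly $s+1$ of its terms at indices in $(0,1)$.
\end{proof}

\begin{lemma}\label{lem:meet}
If $S$ guards $X$ and $S'$ guards $Z$, then $S'\cup(S\cap Z)$ guards $X\cap Z$.
\end{lemma}

\begin{proof}
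Let $\bar a,\bar b$ from $X\cap Z$ have the same type over $S'\cup(S\cap Z)$.
Append $S\cap Z$ to both tuples and use the guard $S'$.
This gives $\bar a\equiv_{S\cup S'}\bar b$.
Next append $S'\cap X$ and use the guard $S$.
This gives $\bar a\equiv_{S\cup S'\cup X^c}\bar b$.
Finally append any finite tuple from $(S\cap Z)\cup(Z\setminus X)$ and use $S'$ again.
We obtain equality of types over $S'\cup(S\cap Z)\cup(Z\setminus X)\cup Z^c$, as required.
\end{proof}

\begin{proposition}\label{prop:width}
Every nonempty finite $B\subseteq\Mon$ is the set of leaves of a binary tree with the following property.
For each node $v$, the set $B_v$ of leaves above $v$ equals $B\cap X$ for some $X$ guarded by at most $N$ elements.
\end{proposition}

\begin{proof}
Suppose that $S$ guards $X$, that $|S|\le N$, and that $B\cap X\ne\emptyset$.
We construct such a tree on $B\cap X$ by lexicographic induction on $(|B\cap X|,|S|)$.
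The proposition is the case $X=\Mon$, $S=\emptyset$.
There is nothing to do if $|B\cap X|=1$.

If $|S|<N$, pick $b\in B\cap X$.
Then $S\cup\{b\}$ guards $X\setminus\{b\}$, and $\emptyset$ guards $\{b\}$.
Join the leaf $b$ to the tree for $X\setminus\{b\}$.

If $|S|=N$, take $Z$ from Lemma \ref{lem:balanced}.
By Lemma \ref{lem:meet}, both $X\cap Z$ and $X\setminus Z$ have guards of size at most $s+N-(s+1)<N$.
Join their trees, or use just one of them if the other set misses $B$.
\end{proof}

\section{From tree decompositions to graftings}\label{sec:nest}

\subsection{Forms and terms}

Let $Q$ be a finite set with a distinguished element $0$.
A \emph{form} on a finite set $X$ is a $Q$-valued function of the inputs $\xi:X\to Q$ having at most $k$ nonzero values, which sends the zero input to $0$.
We view a form as a relational structure on $X$.
For $j\le k$ and $a_1,\dots,a_j,a\in Q$, one relation lists the tuples of distinct $x_1,\dots,x_j$ such that the input $x_i\mapsto a_i$, zero elsewhere, has value $a$.
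Passing to a substructure amounts to setting the other inputs to $0$.

A \emph{term} is a finite rooted tree, with at least one inner node, in which each inner node carries a form on its set of children.
Evaluating toward the root gives a form on the leaves, the \emph{value} of the term.
For nodes $u\unlhd v$, let $\rho_{uv}:Q\to Q$ give the value at $u$ as a function of the value at $v$, when all side branches have value $0$.
Thus $\rho_{uw}=\rho_{uv}\rho_{vw}$ for $u\unlhd v\unlhd w$.
The \emph{rank} of a map is the size of its image.
A term is \emph{binary} if every node has at most two children.

A term with root $o$ is \emph{faithful} if, for each inner node $v$, the map $\rho_{ov}$ is injective on the range $R_v$ of the form at $v$.
For a class $\mc F$ of forms, consider terms all of whose forms lie in $\mc F$.
Let $\mc F^{(d)}$ consist of the substructures of values of such terms with at most $d$ inner nodes on each branch.
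Let $\mc F^\sharp$ consist of the substructures of values of such terms that are faithful.

\begin{lemma}\label{lem:forms}
If $\mc F$ is arboreal, so are $\mc F^{(d)}$ and $\mc F^\sharp$.
\end{lemma}

\begin{proof}
Regard a term as a grafting whose decorations are its forms.
Leaves are atoms, and inner children are holes.
We add labels from a finite set so that the value on an input with support $Y$ is determined by the reduced grafting spanned by $Y$.
The value is then a quantifier-free reduct of a member of $G(\mc F^\Lambda)$.

We evaluate at the spanned nodes, starting from the top.
Suppose that $v$ is attached to a hole of a spanned node, and that $w\unrhd v$ is the next spanned node.
We need to know $\rho_{vw}$ on $R_w$.
For the lowest spanned node $w$, we need to know $\rho_{ow}$.

For $\mc F^{(d)}$, label each element of the decoration at $w$ by the depth of $w$ and the list of all maps $\rho_{vw}$ with $v\unlhd w$.
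For $\mc F^\sharp$, label it by $\rho_{ow}$.
In addition, label each hole by $\rho_{ov}$ and $R_v$, where $v$ is the attached child.
For $a\in R_w$, faithfulness identifies $\rho_{vw}(a)$ as the unique $b\in R_v$ with $\rho_{ov}(b)=\rho_{ow}(a)$.
\end{proof}

A \emph{partial tuple} is a map $\bar b$ from a subset of $[k]$ to $\Mon$.
Its type is understood to include its domain, and $\bar b\restriction X$ is its restriction to the coordinates with values in $X$.
Take $Q$ large enough to code the subsets of $[k]$ and the types of partial tuples.
The empty set and the type of the empty tuple both get the code $0$.

A term \emph{parses} a finite set $B$ if the elements of $B$ can be placed at distinct leaves so that the following holds for every partial tuple $\bar b$ from $B$.
When the leaf of $b$ receives $\{i:b_i=b\}$ and unused leaves receive $0$, the value is $\tp(\bar b)$.
The structure on $B$ is then a quantifier-free reduct of the restriction of the value to $B$, by formulas independent of $B$.

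\begin{lemma}\label{lem:parse}
For a suitable $Q$, every nonempty finite $B\subseteq\Mon$ is parsed by a binary term.
\end{lemma}

\begin{proof}
If $|B|=1$, use a single unary node.
Otherwise take the tree from Proposition \ref{prop:width}.
The number of types over $B\setminus B_v$ of partial tuples from $B_v$ is bounded independently of $B$ and $v$, since there are boundedly many types over a guard.
Code these types by elements of $Q$, with $0$ for the empty tuple, using the prescribed codes at the leaves and the root.

Let $v$ have children $v_0,v_1$.
Suppose that $\bar a\equiv_{B\setminus B_{v_0}}\bar a'$ in $B_{v_0}$ and $\bar b\equiv_{B\setminus B_{v_1}}\bar b'$ in $B_{v_1}$.
Then $\bar a\bar b$, $\bar a'\bar b$ and $\bar a'\bar b'$ have the same type over $B\setminus B_v$.
So the code at $v$ is a function of the codes at $v_0$ and $v_1$.
Extend this function arbitrarily to a form.
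\end{proof}

We fix such a $Q$ from now on.

\subsection{Splitting a repetitive stretch}

The next lemma is the step that fails for long paths.

\begin{lemma}\label{lem:split}
There is $c\ge3$ with the following property.
Let a binary term $t$ parse $B$.
Let $w_0\lhd\dots\lhd w_c$ be nodes such that every $\rho_{w_{i-1}w_i}$ equals the same idempotent map $e$.
Let $t_i$ be the subterm at $w_{i-1}$ with the subterm at $w_i$ removed.
Then, for some $1<i<c$, $B$ is also parsed by the term obtained by replacing $t_i$ with two successive copies of $t_i$, separated by a unary node carrying $e$.
\end{lemma}

\begin{proof}
For $1\le i\le c$, let $P_i$ be the set of elements of $B$ placed in $t_i$.
Let $P_0$ consist of those placed outside the subterm at $w_0$, and $P_{c+1}$ of those placed in the subterm at $w_c$.
On the input given by a partial tuple $\bar b$, the corresponding parts of $t$ compute maps $g_i(\bar b):Q\to Q$, the last of them constant, and
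\begin{equation}\label{eq:product}
\tp(\bar b)=g_0(\bar b)g_1(\bar b)\cdots g_{c+1}(\bar b)(0).
\end{equation}
The map $g_i(\bar b)$ depends only on $\bar b\restriction P_i$.
For $1\le i\le c$, it equals $e$ when that restriction is empty.

Call a pair $(Y,Y')$ of disjoint subsets of $P_i$ \emph{valid} if, for all $\bar b$ from $(B\setminus P_i)\cup Y\cup Y'$, equation \eqref{eq:product} remains true after the substitution
\begin{equation}\label{eq:subst}
g_i(\bar b)\quad\longmapsto\quad g_i(\bar b\restriction Y)\,e\,g_i(\bar b\restriction Y').
\end{equation}
The pair $(\emptyset,\emptyset)$ is valid, since $e^3=e$.
It suffices to find a valid partition of some $P_i$ with $1<i<c$.
We then place $Y$ in the lower copy of $t_i$ and $Y'$ in the upper one.

Suppose there is none.
For each $i$ with $2k<i\le c-2k$, choose a maximal valid pair $(Y,Y')$ in $P_i$ and an element $z_i\in P_i\setminus(Y\cup Y')$.
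Choose two partial tuples showing that $(Y\cup\{z_i\},Y')$ and $(Y,Y'\cup\{z_i\})$ are not valid.
They have at most $2k$ entries in total, including $z_i$.
So there are $i-2k\le i^-<i<i^+\le i+2k$ such that $P_{i^-}$ and $P_{i^+}$ contain none of these entries.
List the entries other than $z_i$ in four tuples:
\begin{itemize}
\item $\bar l_i$ lists those in $P_j$ with $j<i^-$;
\item $\bar u_i$ lists those in $Y$, or in $P_j$ with $i^-<j<i$;
\item $\bar v_i$ lists those in $Y'$, or in $P_j$ with $i<j<i^+$;
\item $\bar h_i$ lists those in $P_j$ with $j>i^+$.
\end{itemize}
Put $\bar x_i=\bar u_iz_i\bar v_i$.
Define the \emph{weight} of a partial tuple from $\bar l_i$, $\bar x_i$ or $\bar h_i$ to be, respectively,
\[
g_0\cdots g_{i^-},\qquad g_{i^-}\cdots g_{i^+},\qquad g_{i^+}\cdots g_{c+1},
\]
evaluated at that partial tuple.
The factors with indices $i^\pm$ equal $e$, so weights absorb further factors $e$ at those ends.

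Record the lengths of the four tuples, and the weights as functions of the positions used.
The number of possible records is bounded independently of $c$.
As $c$ grows, we therefore find arbitrarily large sets $I$ of indices, more than $4k$ apart, with the same record.
Put $\bar l=\bar l_{\min I}$ and $\bar h=\bar h_{\max I}$.

Consider a partial tuple with entries from $\bar l$, the $\bar x_i$ for $i\in I$, and $\bar h$.
By \eqref{eq:product}, its type is obtained by multiplying the weights of its parts in order.
An empty part in some $\bar x_i$ has weight $e$ and may be omitted.
By quantifier elimination, $(\bar x_i)_{i\in I}$ is indiscernible over $\bar l\bar h$, and $\bar l\bar x_i\bar h\equiv\bar l_i\bar x_i\bar h_i$.

Substitution \eqref{eq:subst} replaces the weight of the part in $\bar x_i$ by the product of two weights, those of its lower and upper portions.
Here $\bar u_i$ is lower, $\bar v_i$ is upper, and $z_i$ is on whichever side it was added to.
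Moving the two portions to different indices of $I$, with no other part between them, has the same effect.
Validity of the maximal pairs and the two failures therefore give, for $i<j$ in $I$:
\begin{enumerate}
\item[(a)] $\bar u_i\bar v_i$ and $\bar u_i\bar v_j$ have the same type over $\bar l\bar h$ and all $\bar x_n$ with $n<i$ or $n>j$;
\item[(b)] $\bar u_iz_i\bar v_i\not\equiv_{\bar l\bar h}\bar u_iz_i\bar v_j$ and $\bar u_jz_j\bar v_j\not\equiv_{\bar l\bar h}\bar u_iz_j\bar v_j$.
\end{enumerate}

If no $c$ works, compactness gives a sequence $(\bar x_i)_{i\in\mathbb Q}$ that is indiscernible over some $\bar l\bar h$ and satisfies (a) and (b).
Append $\bar l\bar h$ to every $\bar u_i$.
By (a), there is an element $z$ such that $\bar u_0z\bar v_1$ and $\bar u_0z_0\bar v_0$ have the same type over all $\bar x_n$ with $n\notin[0,1]$.
By (b),
\[
\bar u_0z\bar v_2\equiv\bar u_0z_0\bar v_2\not\equiv\bar u_0z\bar v_1,
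\qquad
\bar u_{-1}z\bar v_1\equiv\bar u_{-1}z_0\bar v_0\not\equiv\bar u_0z\bar v_1.
\]
The endless sequences $(\bar u_i)_{i<1/2}$ and $(\bar v_i)_{i>1/2}$ are mutually indiscernible.
The first is not indiscernible over $z\bar v_1$, and the second is not indiscernible over $\bar u_0z$.
By Fact \ref{fact:BL}(2), neither is indiscernible over $z$.
This contradicts dp-minimality.
\end{proof}

\subsection{Bounded nesting}

Let $q=|Q|$.
Choose $d$ so that every coloring of the pairs from $d+1$ points by maps $Q\to Q$ has a monochromatic set of size $c+1$.
Let $\mc F_{q+1}$ be the class of forms on at most two elements, and put
\[
\mc F_r=\bigl(\mc F_{r+1}^{(d+1)}\bigr)^\sharp\qquad(r=q,\dots,1).
\]
By Lemma \ref{lem:forms}, these classes are arboreal.
Each contains all unary forms.

A \emph{piece} of a term is a nonempty connected set $K$ of inner nodes.
Its \emph{ports} are the children of its nodes that lie outside $K$, and it computes a form on its ports.
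A piece with least node $o$ is \emph{$r$-full} if $\rho_{ov}$ has rank at least $r$ for every $v\in K\setminus\{o\}$.

\begin{lemma}\label{lem:nest}
Let $1\le r\le q+1$.
Suppose that a binary term parses $B$, and that $K$ is an $r$-full piece with least node $o$.
Then the subterm at $o$ can be replaced by a binary term, with root $o'$ and a piece $K'\ni o'$, so that:
\begin{enumerate}
\item the whole term still parses $B$;
\item the form computed by $K'$ belongs to $\mc F_r$;
\item the subterm at each port $x'$ of $K'$ is a copy of the subterm at some port $x$ of $K$ with $\rho_{o'x'}=\rho_{ox}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use downward induction on $r$.
If $r=q+1$, then $K=\{o\}$ and nothing needs to change.
Let $r\le q$.

\emph{Step 1: inserting breaks.}
We enlarge the piece by repeated use of Lemma \ref{lem:split}, keeping it $r$-full and keeping (1) and (3).
Copies of nodes of the piece belong to the piece, as do the new unary nodes.
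We call the new unary nodes and their copies \emph{breaks}.
Deleting the breaks divides the piece into \emph{components}.
Call a chain $v_0\lhd\dots\lhd v_d$ \emph{long} if each $\rho_{v_{i-1}v_i}$ has rank at most $r$.

Suppose that a component $C$ contains a long chain.
By the choice of $d$, it has a subchain $w_0\lhd\dots\lhd w_c$ on which all maps $\rho_{w_iw_j}$ with $i<j$ equal one map $e$.
This map is idempotent and has rank at most $r$.
Its rank is exactly $r$, because $\rho_{ow_1}=\rho_{ow_0}e$ and the piece is $r$-full.
Apply Lemma \ref{lem:split}, doubling $t_i$ for some $1<i<c$.

Since $\rho_{ow_{i-1}}=\rho_{ow_{i-2}}e$, we have $\rho_{ow_{i-1}}e=\rho_{ow_{i-1}}$.
Hence each node of the new subterm, other than the new break, has the same map to $o$ as the node it copies.
The new break has the map $\rho_{ow_{i-1}}$.
So $r$-fullness and (3) persist.
The component $C$ is replaced by a lower and an upper component.
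Both are smaller than $C$, as the lower one omits $w_i$ and the upper one omits $w_0$.
Components above $C$ may be duplicated, and all others are unchanged.

Finitely many such operations remove all long chains from the components.
To see this, we show by induction on $|C|$ that $C$ can be treated whenever no component above it has a long chain.
Split $C$ once, treat the upper component, and then treat the lower one.
At both stages the components above the one being treated have no long chain, so the induction hypothesis applies.
Initially $K$ is the only component.

At the end, a break $b$ carries an idempotent $e_b$ of rank $r$.
Applying $r$-fullness to the child of $b$, we see that $\rho_{ob}e_b$ has rank at least $r$.
Consequently
\begin{equation}\label{eq:inj}
\rho_{ob}\text{ is injective on }e_b(Q).
\end{equation}

\emph{Step 2: dividing components into layers.}
Let $v$ be the least node of a component.
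Its first \emph{layer} consists of $v$ and all nodes $w\rhd v$ of the component for which $\rho_{vw}$ has rank greater than $r$.
This is an $(r+1)$-full piece.
Start a new layer in the same way at each minimal remaining node, and continue.
The map between the least nodes of two successive layers has rank at most $r$.
As there is no long chain, a branch meets at most $d$ layers of any component.

\emph{Step 3: treating the layers.}
Apply the induction hypothesis to the layers one at a time, treating a layer only after all layers above it.
Each layer is replaced by a piece computing a form in $\mc F_{r+1}$.
Only parts already treated are duplicated, so the process ends.
By (3) for $r+1$, it preserves the maps from the breaks and the ports to the root.
It also preserves the bound of $d$ layers per component along a branch.
Let $K'$ be the resulting piece.
It satisfies (1), (3) and \eqref{eq:inj}.

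Contract each component of $K'$, together with the break immediately below it if there is one, to a single node.
The form at this node belongs to $\mc F_{r+1}^{(d+1)}$.
If the node includes the break $b$, then its range lies in $e_b(Q)$.
By \eqref{eq:inj}, the contracted term is faithful.
Its value is the form computed by $K'$, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:structure}]
Let $\mb M$ be finitely homogeneous and monadically NIP.
By Lemma \ref{lem:parse}, each nonempty member of its age is parsed by a binary term.
The set of all inner nodes is a $1$-full piece.
By Lemma \ref{lem:nest}, we may therefore assume that the value of the term lies in $\mc F_1$.
Thus $\age(\mb M)\subseteq\Phi(\mc F_1)$ for a reduct map $\Phi$, and $\age(\mb M)$ is arboreal.
This proves (1)$\Rightarrow$(3) in Theorem \ref{thm:structure}.

Theorem \ref{thm:arboreal} gives (3)$\Rightarrow$(2) and the final assertions of Theorem \ref{thm:structure}.
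Fact \ref{fact:growth} gives (2)$\Rightarrow$(1).
Finally, $\age(\mb M)$ is Ramsey covered by Theorem \ref{thm:arboreal}(3), so Lemma \ref{lem:expansion} yields Theorem \ref{thm:main}.
\end{proof}

\section{Discussion}\label{sec:discussion}

\subsection{Scope of the method}

Theorem \ref{thm:structure} shows that, among finitely homogeneous structures, iterated grafting reaches exactly the monadically NIP ones.
Together with Fact \ref{fact:growth}, it also gives a gap: the growth of a finitely homogeneous structure is either at most exponential or eventually at least $\lfloor n/l\rfloor!$ for some $l$.

The general question of Bodirsky, Pinsker and Tsankov is not settled here.
For example, the limits of betweenness relations and of $D$-relations studied in \cite{ABM24} are tree-like and NIP, but not monadically NIP, so Theorem \ref{thm:main} does not apply to them.

\subsection{Further questions}

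Two parts of the conjecture of Braunfeld and Laskowski are not proved in this paper.
We do not show that a well-quasi-ordered age implies monadic NIP.
We also do not treat $\omega$-categorical structures in infinite languages.
The bound on arities enters in Lemma \ref{lem:cut}, where non-indiscernibility needs witnesses of bounded size, in Lemma \ref{lem:balanced}, and in Lemma \ref{lem:split}, where a term must determine complete types.
A positive answer to the following question would extend Theorem \ref{thm:main} to all $\omega$-categorical monadically NIP structures.
Lachlan \cite{Lac92} gave a positive answer in the monadically stable case.

\begin{question}
Is every countably infinite $\omega$-categorical monadically NIP structure first-order interdefinable with a finitely homogeneous structure?
\end{question}

\end{document}
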